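\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\title{On the Size of the Homotopy Groups of a Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\F}{{\bf F}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Sp}{{\bf S}}
\newcommand{\cF}{\mathcal F}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Conf}{\operatorname{Conf}}

\begin{document}

\begin{abstract}
For every prime $p$ and every $n\geq2$, the largest $p$-rank of the groups $\pi_j(S^n)$ with $N\leq j\leq 2N$ is $\exp(\Theta(\log^3N))$. The upper bound is due to Burklund and Senger; we prove the lower bound. In particular, the number of generators of $\pi_j(S^3)$ is not bounded by any polynomial in $j$.
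\end{abstract}
\maketitle

\section{Introduction}

This article is concerned with the size of the homotopy groups of a fixed sphere. Wu [Wu] exhibited each homotopy group of $S^3$ as the center of a group with an explicit presentation, and pointed out that the difficulty then lies in analyzing the center. We determine how large these centers become, up to a constant in the exponent, and we do the same for every other sphere.

\begin{definition}
The {\bf $p$-rank} of a finitely generated abelian group or $\Z_{(p)}$-module $M$ is $\rank_pM=\dim_{\F_p}M/pM$.
\end{definition}

\begin{theorem}\label{main}
Let $p$ be a prime and let $n\geq2$. There are constants $0<c<C$ such that, for all sufficiently large $N$,
$$
\exp(c\log^3N)\ \leq\ \max_{N\leq j\leq 2N}\rank_p\pi_j(S^n)\ \leq\ \exp(C\log^3N).
$$
\end{theorem}

The upper bound is a theorem of Burklund and Senger [Bu, Theorem A.2]. Our contribution is the lower bound.

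\begin{notations}
In the free group on $y_0,\dots,y_j$, put $y_{-1}=(y_0\cdots y_j)^{-1}$. Let $G_j$ be the quotient by all iterated commutators of the elements $y_i^{\pm1}$ in which every index $-1\leq i\leq j$ occurs. By [Wu, Theorem 1.2], the center $Z(G_j)$ is $\pi_{j+2}(S^3)$ for $j\geq1$.
\end{notations}

\begin{corollary}\label{centers}
For every prime $p$, $\ \max_{j\leq N}\rank_pZ(G_j)=\exp(\Theta(\log^3N))$.
\end{corollary}

For the other spaces studied in [Wu], we obtain

\begin{corollary}\label{kpi}
Suppose that $K(\pi,1)$ has finitely many cells in each dimension and that $\widetilde H_*(\pi;\F_p)\neq0$. Then there is $c>0$ such that $\rank_p\pi_j(\Sigma K(\pi,1))\geq\exp(c\log^3j)$ for infinitely many $j$.
\end{corollary}

Serre [Se] showed that infinitely many of the groups $\pi_j(S^n)$ are nonzero. Ivanov, Mikhailov and Wu [IMW] completed the proof that $\pi_j(S^2)\neq0$ for all $j\geq2$. Henn [He] and Boyde [By] gave exponential upper bounds for the ranks, and Huang and Wu [HuW] asked whether the growth is in fact exponential. The Burklund--Senger bound shows that it is not. We know of no earlier proof that, for fixed $n$, the ranks are even unbounded. Theorem~\ref{main} concerns the maximum over a range of dimensions; it says nothing about an individual $j$.

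The method is to test the sphere against a ring spectrum $R$ with few cells and many homotopy classes. We take a chromatic height $h$ proportional to $\log N$. In the relevant range, $R$ has $\exp(O(h^2))$ cells, while $\pi_*R$ contains $\exp(ch^3)$ independent classes on which a high power of $v_h$ acts injectively. We show that this power of $v_h$ factors through the $R$-homology of a spectrum whose homotopy groups, in that range, are the groups $\pi_j(S^n)$ with $j\geq N$. For this we must produce a $v_h$-periodic class on $S^n$ and detect it in a finite spectrum. All dimensions involved have to be bounded by $p^{O(h)}$, since otherwise the cells of $R$ would outnumber its homotopy classes.

Several ingredients have earlier sources. The ring $R$ is a deformation of the Thom spectrum $y(m)$ of Mahowald, Ravenel and Shick [MRS], who related its homotopy to the homology of a triple loop space. Burklund [Bu] drew conditional lower bounds in the stable setting from their conjectures on these spectra; we use none of those conjectures. Section 3 is a quantitative form of an argument of Hopkins and Smith [HS]. Section 4 is in the spirit of the comparison theorems of Kuhn [K1] and Behrens--Rezk [BR]. Our treatment of the high layers of the Goodwillie tower follows Arone and Mahowald [AM].

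Section 2 constructs $R$ and proves the counting theorem. Section 3 constructs periodic classes on small complexes, and Section 4 constructs the detecting spectrum. These are applied to spheres in Section 5, where Theorem~\ref{lower} is the lower bound of Theorem~\ref{main}. Section 6 contains the proofs of Corollaries~\ref{centers} and~\ref{kpi}.

In Sections 2--5, spaces and spectra are localized at $p$. We write $\Sp$ for the sphere spectrum and $H$ for $H\F_p$, and homology has coefficients in $\F_p$ unless others are shown. We put
$$
\nu=|v_h|=2p^h-2,\qquad K_*=K(h)_*,
$$
and $k(h)$ is connective Morava $K$-theory. Constants implied by $O(\ )$ depend only on $p$ and $n$.

\section{Ring spectra with many periodic classes}

In this section, we prove that a spectrum through which a certain periodic map factors must have large homotopy groups.

Let $J_j$ be the $j$-th stage of the James construction $J_\infty\simeq\Omega S^3$ on $S^2$. By the theorem of Mahowald and Hopkins, $H$ is the Thom spectrum of a double loop map $\Omega^2S^3\to BGL_1\Sp$. Let $y_j$ be the Thom spectrum of its restriction to $\Omega J_j$. It is an $E_1$-ring, and the map $y_j\to H$ is $2j$-connected. In particular $\pi_iy_j=0$ for $0<i<2j$.

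For $j\geq2$ we have $J_j=J_{j-1}\cup e^{2j}$, so $\Omega J_j$ is the pushout of $*\leftarrow\Omega S^{2j-1}\to\Omega J_{j-1}$ in $E_1$-spaces. The Thom spectrum functor preserves such pushouts [AB]. Hence $y_j$ is obtained from $y_{j-1}$ by attaching one $E_1$-cell along a class
$$
\theta_j\in\pi_{2j-2}\,y_{j-1}.
$$

For $q=p^m$, the spectrum $y_{q-1}$ is the $y(m)$ of [MRS]. We recall two facts from there. First, the James--Hopf map gives a fiber sequence
$$
J_{q-1}\to\Omega S^3\to\Omega S^{2q+1}.
$$
Second, $H_*y_{q-1}\to H_*H$ is injective, and its image is a subalgebra with at most $2m$ generators.

The ring $\Lambda=\Sigma^\infty_+\Omega^3S^{2q+1}$ is the free $E_3$-ring on $S^{2q-2}$. It is therefore graded by weight:
$$
\Lambda=\bigvee_{W\geq0}\Lambda_W,\qquad \Lambda_W=\Conf_W({\bf R}^3)_+\wedge_{\Sigma_W}S^{(2q-2)W}.
$$
The homology of $\Lambda_W$ lies in the interval of degrees
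$$
I_W=[2qW-2W,\ 2qW].
$$

\begin{lemma}\label{y}
Let $W_0\leq q-2$. Then $\pi_iy_{q-1}\cong\bigoplus_{W\leq W_0}H_i\Lambda_W$ for $i\leq2qW_0$.
\end{lemma}

\begin{proof}
The map $\Omega J_{q-1}\to\Omega^2S^3$ is a principal fibration with group $\Omega^3S^{2q+1}$, and the spherical fibration on its total space is pulled back from its base. Thus $y=y_{q-1}$ is a right $\Lambda$-module with $y\wedge_\Lambda\Sp\simeq H$.

Filter $y$ by the spectra $y\wedge_\Lambda\Lambda_{\geq W}$, whose connectivity tends to infinity. The ring $\Lambda$ acts on $\Lambda_{\geq W}/\Lambda_{\geq W+1}$ through $\Sp$, so the layers are $H\wedge\Lambda_W$. For $W\leq q-2$ we have $\min I_{W+1}-\max I_W\geq2$. Hence there are no differentials or extensions in the stated range.
\end{proof}

\begin{lemma}\label{count}
For $i\geq4$, $\ \sum_{W\leq p^{4i}}\dim H_*\Lambda_W\geq p^{i^3}$.
\end{lemma}

\begin{proof}
By [Co], $H_*\Lambda$ contains a polynomial algebra on classes $z_{a,b}$ of weight $p^{a+b}$, for $a,b\geq1$. If $x$ is the bottom class, they are $Q_1^aQ_2^bx$ for $p=2$, and $\beta Q_{p-1}^a\beta Q_{2(p-1)}^bx$ for $p$ odd, in lower indexing. Consider the monomials in the $z_{a,b}$ with $a,b\leq i$ in which all exponents are less than $p^i$. There are $p^{i^3}$ of them, and their weights are at most $i^2p^{3i}\leq p^{4i}$.
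\end{proof}

Since $\nu$ is even, the free $E_1$-ring $\Sp[v]=\bigvee_{s\geq0}S^{s\nu}$ has the structure of an augmented $E_2$-ring [Lu, \S3.4; HW, \S4.1]. For an $E_1$-algebra $R$ over $\Sp[v]$, the element $v$ is central in $\pi_*R$, and $R/v=\Sp\wedge_{\Sp[v]}R$ is an $E_1$-ring. There is a cofiber sequence
\begin{equation}\label{bock}
\Sigma^\nu R\stackrel{v}{\longrightarrow}R\longrightarrow R/v .
\end{equation}

\begin{proposition}\label{R}
There is a sequence of connective $E_1$-algebras $R_{p^h-1}\to R_{p^h}\to\cdots$ over $\Sp[v]$ whose reduction modulo $v$ is $y_{p^h-1}\to y_{p^h}\to\cdots$. Its colimit $R_\infty$ has $\pi_*R_\infty=\F_p[v]$, and $R_\infty[v^{-1}]\simeq K(h)$ as a spectrum.
\end{proposition}

\begin{proof}
Put $R_{p^h-1}=\Sp[v]\wedge y_{p^h-1}$, and form $R_{p^h}$ by attaching an $E_1$-cell over $\Sp[v]$ along $\theta_{p^h}-v$. Now let $j>p^h$ and suppose that $R_{j-1}$ has been constructed. By (\ref{bock}) and induction on the degree, $\pi_iR_{j-1}=0$ for odd $i<2j-2$. The obstruction to lifting $\theta_j$ to $R_{j-1}$ lies in $\pi_{2j-3-\nu}R_{j-1}=0$. Choose a lift and attach an $E_1$-cell along it to form $R_j$. Base change preserves cell attachments, so $R_j/v\simeq y_j$.

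It follows that $R_\infty/v\simeq H$, and so $\pi_*R_\infty=\F_p[v]$. The homotopy of $R_\infty[v^{-1}]$ is a graded field. By [HS, Proposition 1.8], this spectrum is a wedge of suspensions of $K(i)$ for some $1\leq i\leq\infty$. Thus $R_\infty$ is a wedge of suspensions of $k(i)$, where $k(\infty)=H$.

The class $\theta_{p^h}$ has zero Hurewicz image, because $H_*y_{p^h-1}$ injects into $H_*H$. Its image in $\pi_*R_\infty$ is $v$. So $v$ is not the bottom class of a wedge summand, and it must lie in the summand that begins in degree $0$. As there is no homotopy in degrees strictly between $0$ and $\nu$, this forces $i=h$. There is then only one summand.
\end{proof}

\begin{notations}\label{param}
Let $h\geq64$, and let $m\geq h$ satisfy $m\equiv\lfloor h/2\rfloor\pmod h$. Put
$$
q=p^m,\qquad q_0=p^{\lfloor h/2\rfloor},\qquad\delta=\lfloor p^{h/4}\rfloor,\qquad\Delta=\lfloor q_0/4\rfloor,
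$$
and write $R=R_{q-1}$ and $y=y_{q-1}$. The congruence on $m$ gives $2q\equiv2q_0\pmod\nu$.
\end{notations}

The purpose of this choice is that the intervals $I_W$ with $W\leq\Delta$ remain separated after reduction modulo $\nu$.

\begin{lemma}\label{sparse}
With these notations:
\begin{enumerate}
\item $\pi_iR\to\pi_iy$ is surjective for $i\leq2q\Delta$;
\item $v^s:\pi_iR\to\pi_{i+s\nu}R$ is injective if $i+s\nu<2q\Delta$;
\item $\pi_{s\nu}R$ is generated by $v^s$ if $0\leq s\nu\leq2q\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i=2qW-e\in I_W$ and $i'=2qW'-e'\in I_{W'}$, with $W,W'\leq\Delta$. Suppose that $i'-i\equiv\epsilon\pmod\nu$, where $\epsilon\in\{0,1\}$. We claim that $i'-i=\epsilon$.

The integers $2q_0W-e$ and $2q_0W'-e'$ are congruent to $i$ and $i'$ modulo $\nu$, and both lie in $[0,p^h/2]$. Hence
$$
2q_0(W'-W)=e'-e+\epsilon .
$$
The right side has absolute value at most $2\Delta+1<2q_0$. So $W=W'$ and $i'-i=e-e'=\epsilon$, as claimed.

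By (\ref{bock}), the group $\pi_jR$ has a finite filtration whose layers are subquotients of the groups $\pi_{j-s\nu}y$ with $s\geq0$. Suppose that $i'\leq2q\Delta$ and $\pi_{i'}y\neq0$. Lemma~\ref{y} and the claim for $\epsilon=1$ show that $\pi_{i'-1-s\nu}y=0$ for all $s\geq1$. Hence $\pi_{i'-1-\nu}R=0$. So the boundary map of (\ref{bock}) vanishes on $\pi_{i'}y$, which gives (1) and (2).

The claim for $\epsilon=0$ and $i=0$ shows that $\pi_{s\nu}y=0$ for $0<s\nu\leq2q\Delta$. This gives (3).
\end{proof}

\begin{theorem}\label{counting}
Use Notations~\ref{param}. Let $Z\to E\to F$ be maps of spectra whose composite is nonzero on $K_*$. Suppose that $Z$ is finite with cells in $[t-q,t]$, that $F$ is finite with cells in $[-q/2,q/2]$, and that $E$ is connective of finite type. Put $t'=t+2q\delta$, and suppose that $t\geq 0$ and $t'+q<2q\Delta$. Then
$$
\sum_{j\leq t'}\rank_p\pi_jE\ \geq\ \frac{p^{\lfloor h/16\rfloor^3}}{(t'+1)^{2m+1}} .
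$$
\end{theorem}

\begin{proof}
By (\ref{bock}), $(R_\infty)_*Z/v$ embeds in $H_*Z$. So $(R_\infty)_*Z$ is generated over $\F_p[v]$ by classes in degrees $[t-q,t]$. The corresponding statement holds for the dual of $F$.

The composite $Z\to F$ is nonzero in the homology theory $R_\infty[v^{-1}]$, for which homology and cohomology are dual. Hence there are classes
$$
z\in(R_\infty)_iZ,\quad t-q\leq i\leq t,\qquad\quad\phi\in R_\infty^e(F),\quad |e|\leq q/2,
$$
such that $\phi$ evaluates on the image of $z$ to $v^s$, where $s\nu=i-e$.

The map $R\to R_\infty$ is $(2q-2)$-connected, since its reduction modulo $v$ is. So $z$ and $\phi$ lift to $R$. The lifts define maps of left $R$-modules
$$
\Sigma^iR\to R\wedge Z\to R\wedge E\to R\wedge F\to\Sigma^eR .
$$
The composite is right multiplication by an element of $\pi_{s\nu}R$ that maps to $v^s$ in $\pi_*R_\infty$. By Lemma~\ref{sparse}(3), this element is $v^s$. By Lemma~\ref{sparse}(2), $\pi_jR$ therefore injects into $R_{i+j}E$ for $j\leq2q\delta$. All these groups are $\F_p$-vector spaces, since $\pi_0R=\F_p$. Lemmas~\ref{sparse}(1), \ref{y} and~\ref{count} now give
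$$
\sum_{j\leq t'}\dim R_jE\geq p^{\lfloor h/16\rfloor^3}.
$$

The integral homology of $R$ is killed by $p$. So for a finitely generated $\Z_{(p)}$-module $M$, the length of $H_j(R;M)$ is at most $\rank_pM\cdot\dim H_jR$. The Postnikov filtration of $E$ then gives
$$
\sum_{j\leq t'}\dim R_jE\ \leq\ \Big(\sum_{j\leq t'}\rank_p\pi_jE\Big)\Big(\sum_{j\leq t'}\dim H_jR\Big).
$$
By (\ref{bock}), $H_*R$ is no larger in each degree than $(H_*y)[v]$. This is a graded commutative algebra on at most $2m+1$ generators, so the last factor is at most $(t'+1)^{2m+1}$.
\end{proof}

\section{Periodic classes on small complexes}

In this section, we realize all powers of $v_h$ on complexes of width $p^{O(h)}$.

Let $A$ be the Steenrod algebra. Let $A(j)$ be the subalgebra generated by $Sq^1,\dots,Sq^{2^j}$ if $p=2$, and by $\beta,P^1,\dots,P^{p^{j-1}}$ if $p$ is odd. It contains the Milnor primitives $Q_0,\dots,Q_j$. The kernel of $A/\!/A(j)\to\F_p$ lies in degrees at least $2p^j$. All modules below are bounded below and of finite type.

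\begin{lemma}\label{vanish}
Let $M$ be an $A$-module and let $e\leq2p^j$. Suppose that, for all $c$ and all $A$-modules $M'$ concentrated in degrees $\geq c$,
$$
\Ext_{A(j)}^{s,t}(M\otimes M',\F_p)=0\quad\text{for }t<c+es .
$$
Then the same holds with $A$ in place of $A(j)$. In particular, it holds with $e=2p^j$ if $M$ is nonnegatively graded and free over $A(j)$.
\end{lemma}

\begin{proof}
Let $M''$ be the kernel of $A/\!/A(j)\otimes M'\to M'$. It is concentrated in degrees $\geq c+e$. Use induction on $s$ and the exact sequence
$$
\Ext_A^{s-1,t}(M\otimes M'',\F_p)\to\Ext_A^{s,t}(M\otimes M',\F_p)\to\Ext_{A(j)}^{s,t}(M\otimes M',\F_p).\qedhere
$$
\end{proof}

Call $x\in A$ a {\em differential} if it is one of the $Q_i$ or one of the Milnor basis elements $P^s_t$ with $s<t$. We use two known results.

The first is J.~Smith's construction [Ra, Appendix C; HS, \S4]. Let $Y$ be a finite complex with $u=\dim\widetilde H^*Y$, and suppose that $\widetilde H^*Y$ is nonzero in some even degree. There are an integer $l\leq pu^2$ and an idempotent of $\Z_{(p)}[\Sigma_l]$ which splits off a nonzero summand $Y'$ of $\Sigma^\infty Y^{\wedge l}$ with the following property. If $\widetilde H^*Y$ has a nonzero free summand over the algebra generated by a differential, then $H^*Y'$ is free over that algebra. For $p=2$ the idempotent depends only on $u$.

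The second is the criterion of Adams--Margolis and Moore--Peterson (see [MW]). A finite module over a finite sub-Hopf algebra $B$ of $A$ is free if it is free over the algebra generated by each differential in $B$.

\begin{lemma}\label{V}
There is a finite spectrum $V$ with $K_*V\neq0$ and cells in $[0,d_0]$, where $d_0=p^{O(h)}$, having the following property. For every $c$-connective spectrum $Y$ of finite type,
$$
\Ext_A^{s,t}(H^*(Y\wedge V),\F_p)=0\quad\text{for }t-s<c+s\nu .
$$
\end{lemma}

\begin{proof}
Apply Smith's construction to the $2p^{h-1}$-skeleton of $B\Z/p$. The operations $Q_0,\dots,Q_{h-1}$ are nonzero on its one-dimensional class. So the resulting spectrum $V'$ has cohomology free over the exterior algebra $E(Q_0,\dots,Q_{h-1})$. The Atiyah--Hirzebruch spectral sequence for $K(h)$ collapses for this skeleton by dimension. It therefore collapses for its smash powers and their summands, and $K_*V'\neq0$.

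Put $\mathcal E=E(Q_0,\dots,Q_h)$. We also need a nonzero finite spectrum $V''$ with even cells whose cohomology is free over $A(h)/\!/\mathcal E$.

For $p$ odd, this quotient is the algebra generated by $P^1,\dots,P^{p^{h-1}}$. Apply Smith's construction to ${\bf C}P^{p^{h+1}}$. If $x$ is the two-dimensional class, then $(P^s_t)^{p-1}x^{(p-1)p^s}\neq0$ for $s+t\leq h$, so the required free summands exist.

For $p=2$, the quotient is $A(h-1)$ with degrees doubled. Smith's construction on ${\bf R}P^{2^h}$ has $A(h-1)$-free cohomology, since $P^s_tx^{2^s}\neq0$ for $s+t\leq h$, where now $x$ is the one-dimensional class. The construction on ${\bf C}P^{2^h}$ realizes the double of this module.

Let $V=V'\wedge V''$. Then $K_*V\neq0$, and the dimension of $V$ is $p^{O(h)}$. Let $M'$ be an $A$-module in degrees $\geq c$. As an $A(h)$-module, $H^*V\otimes M'$ is a sum of nonnegative suspensions of $A(h)\otimes_{\mathcal E}(H^*V'\otimes M')$. The module $H^*V'\otimes M'$ is free over $E(Q_0,\dots,Q_{h-1})$. So its Ext groups over $\mathcal E$ are the Ext groups over $E(Q_h)$ of a module in degrees $\geq c$. These vanish for $t<c+s(\nu+1)$. Now apply Lemma~\ref{vanish} with $e=\nu+1$.
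\end{proof}

\begin{proposition}\label{T}
There is an integer $d\geq\nu$, with $d=p^{O(h)}$, such that for every $s\geq1$ there are a finite spectrum $T_s$ with cells in $[s\nu-d,s\nu+d]$ and a map $T_s\to\Sp$ which is surjective on $K_*$ and has Adams filtration at least $s-1$.
\end{proposition}

\begin{proof}
Choose $u\in k(h)_iV$, with $0\leq i\leq d_0$, which is not $v_h$-torsion. Let $U$ be the $d_0$-skeleton of $k(h)$, put $Y=k(h)/U$, and let $I$ be the fiber of $\Sp\to H$. The class $v_h^su$ has Adams filtration at least $s$. So it lifts to $\pi_{i+s\nu}(I^{\wedge s}\wedge k(h)\wedge V)$.

The image of this lift in $\pi_{i+s\nu}(I^{\wedge(s-1)}\wedge Y\wedge V)$ has positive Adams filtration. In filtration $l\geq1$, the Adams $E_2$-term of that spectrum is the $E_2$-term of $Y\wedge V$ in filtration $l+s-1$. This vanishes in the stem $i+s\nu$ by Lemma~\ref{V}, since $Y$ is $(d_0+1)$-connective. So the image is zero.

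Hence $v_h^su$ comes from a map $S^{i+s\nu}\to U\wedge V$ of Adams filtration at least $s-1$. This map is nonzero on $K_*$, because the multiplication $K(h)\wedge U\to K(h)$ carries its Hurewicz image to $v_h^su$. Let $T_s\to\Sp$ be its adjoint, where $T_s$ is the $(i+s\nu)$-fold suspension of the dual of $U\wedge V$. Take $d=\max(2d_0,\nu)$.
\end{proof}

\section{Detection in finite spectra}

In this section, we show that the periodic classes in a finite stage of the Goodwillie tower are detected in the Taylor tower of $\Sigma^\infty\Omega^a$, with an explicit bound on $a$.

Let $\Phi$ be the Bousfield--Kuhn functor of height $h$ [Bo, K2]. It takes pointed spaces to $T(h)$-local spectra, preserves fiber sequences, and satisfies $\Phi\Omega^\infty\simeq L_{T(h)}$.

We write $P_j$ for the $j$-th Goodwillie approximation to the identity functor of pointed spaces, so that $P_0=*$. There are fiber sequences of functors
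$$
\Omega^\infty D_j\to P_j\to P_{j-1}\to\Omega^\infty\Sigma D_j,
$$
where $D_j$ is $j$-homogeneous with values in spectra [Go]. Fix a pointed space $X$ and an integer $w\geq1$.

\begin{definition}
For a reduced homotopy functor $\cF$ from pointed spaces to pointed spaces, and for $a\geq0$, let $B_a(\cF)$ be the value at $X$ of the $w$-excisive approximation to $\Sigma^a\Sigma^\infty\Omega^a\cF$.

The evaluation $\Sigma\Omega\to{\rm id}$ induces a map $\sigma:B_{a+1}(\cF)\to B_a(\cF)$. Applying $\Phi$ to the unit $\Omega^a\cF(X)\to\Omega^\infty\Sigma^\infty\Omega^a\cF(X)$ gives a homomorphism
$$
\beta_a:K_*\Phi\cF(X)\to K_*B_a(\cF).
$$
These maps are natural in $\cF$, and $\sigma\beta_{a+1}=\beta_a$. Note that $B_a(\Omega\cF)=\Sigma^{-1}B_{a+1}(\cF)$.
\end{definition}

\begin{lemma}\label{exact}
Let $\cF'\to\cF\to\cF''$ be a fiber sequence and let $a\geq1$. If $x\in K_*B_a(\cF)$ maps to zero in $K_*B_a(\cF'')$, then $\sigma x$ comes from $K_*B_{a-1}(\cF')$.
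\end{lemma}

\begin{proof}
For a fiber sequence of spaces $Y'\to Y\to Y''$, let $C$ be the cofiber of $\Omega Y\to\Omega Y''$. The fiber sequence $\Omega Y\to\Omega Y''\to Y'$ gives a natural map $C\to Y'$. The composite $C\to Y'\to Y$ agrees naturally with $C\to\Sigma\Omega Y\to Y$.

Take $Y=\Omega^{a-1}\cF$, and similarly for $Y'$ and $Y''$. Apply $\Sigma^{a-1}\Sigma^\infty$ and then the $w$-excisive approximation, which is exact. We find that the restriction of $\sigma$ to the fiber of $B_a(\cF)\to B_a(\cF'')$ factors through $B_{a-1}(\cF')$.
\end{proof}

\begin{lemma}\label{loop}
Let $D$ be an $i$-homogeneous functor with values in spectra, where $1\leq i\leq w$. Put $c_0=2wp^h$. For $\cF=\Omega^\infty D$ and every $a\geq0$, the map $\beta_a$ is injective, and its image is $\sigma^{c_0}K_*B_{a+c_0}(\cF)$.
\end{lemma}

\begin{proof}
Let $\bar\rho_j$ be the reduced real permutation representation of $\Sigma_j$. The Taylor tower of $\Sigma^\infty\Omega^\infty$ gives a finite tower for $B_a(\cF)$ with layers
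$$
\big(S^{-a\bar\rho_j}\wedge D(X)^{\wedge j}\big)_{h\Sigma_j},\qquad1\leq j\leq w/i .
$$
On these layers $\sigma$ is induced by $S^0\to S^{\bar\rho_j}$; see [AK]. Let $\varepsilon:B_a(\cF)\to D(X)$ be the projection to the layer $j=1$. It is induced by the counit, so $\varepsilon\sigma=\varepsilon$ and $\varepsilon\beta_a={\rm id}$. It remains to show that $\sigma^{c_0}$ kills the kernel of $\varepsilon$ on $K_*$. For this it is enough that $\sigma^{2p^h}$ is zero on $K_*$ of each layer with $j\geq2$.

By the transfer, we may replace $\Sigma_j$ by a Sylow $p$-subgroup. If this subgroup is intransitive, then $\bar\rho_j$ has a fixed vector and $\sigma$ is null. If it is transitive, then $\bar\rho_j\otimes{\bf C}$ contains a character $\lambda$ of order $p$. The Euler class of $p^h\lambda$ is zero in $K(h)^*(B\Z/p)$. So $S^0\to S^{p^h\lambda}$ becomes null, as a map of Borel equivariant spectra, after smashing with $K(h)$. The map $S^0\to S^{2p^h\bar\rho_j}$ factors through it.
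\end{proof}

\begin{theorem}\label{detect}
Put $c=w(c_0+1)$. For $j\leq w$, the map $\beta_c:K_*\Phi P_j(X)\to K_*B_c(P_j)$ is injective, and its image is $\sigma^cK_*B_{2c}(P_j)$.
\end{theorem}

\begin{proof}
Put $e_j=j(c_0+1)$. We prove by induction on $j$ that
\begin{itemize}
\item[(i)] $\sigma^{e_j}K_*B_{a+e_j}(P_j)$ lies in the image of $\beta_a$ for all $a\geq0$;
\item[(ii)] $\beta_a$ is injective on $K_*\Phi P_j(X)$ for all $a\geq e_j$.
\end{itemize}
Together with $\sigma^c\beta_{2c}=\beta_c$, these give the theorem. The case $j=0$ is trivial.

For (i), let $u\in K_*B_{a+e_j}(P_j)$. By induction, the image of $\sigma^{e_{j-1}}u$ in $K_*B_{a+c_0+1}(P_{j-1})$ has the form $\beta(x')$. The image of $x'$ in $K_*\Sigma D_j(X)$ is killed by $\beta$, so it is zero by Lemma~\ref{loop}. Thus $x'$ lifts to some $x\in K_*\Phi P_j(X)$. By Lemma~\ref{exact}, the element $\sigma(\sigma^{e_{j-1}}u-\beta x)$ comes from $K_*B_{a+c_0}(\Omega^\infty D_j)$. Apply $\sigma^{c_0}$ and Lemma~\ref{loop} to obtain (i).

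For (ii), let $\beta_ax=0$. By induction, $x$ maps to zero in $K_*\Phi P_{j-1}(X)$. So it is the image of some $z\in K_*D_j(X)$. Apply Lemma~\ref{exact} to the fiber sequence
$$
\Omega P_{j-1}\stackrel{\partial}{\longrightarrow}\Omega^\infty D_j\longrightarrow P_j .
$$
It gives $\beta_{a-1}z=\partial u$ for some $u\in K_*B_{a-1}(\Omega P_{j-1})$. Since $a-1\geq e_{j-1}$, statement (i) for $j-1$ gives $\sigma^{e_{j-1}}u=\beta x'$ for some $x'\in K_*\Phi\Omega P_{j-1}(X)$. Then $\beta(z-\partial x')=0$. By Lemma~\ref{loop}, $z=\partial x'$, and so $x=0$.
\end{proof}

\begin{definition}\label{sharp}
Put $b=2c$. Let $\cF$ be one of the functors $P_j$, $\Omega^\infty D_j$, $\Omega^\infty\Sigma D_j$ with $j\leq w$. Let $f:Z=\Sigma^bZ_0\to\cF(X)$ be a map of spaces. Its adjoint gives a map
$$
\tilde f:\Sigma^\infty Z\to\Sigma^b\Sigma^\infty\Omega^b\cF(X)\to B_b(\cF).
$$
By Lemma~\ref{loop} and Theorem~\ref{detect}, we may define
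$$
f_\sharp=\beta_c^{-1}\sigma^c\tilde f_*:K_*\Sigma^\infty Z\to K_*\Phi\cF(X).
$$
\end{definition}

This construction is natural in $\cF$ and in $Z_0$. If $\cF=\Omega^\infty D$, then $f_\sharp$ is induced by the stable map $\Sigma^\infty Z\to D(X)$ adjoint to $f$.

\begin{lemma}\label{finite}
For $X=S^n$, the spectrum $B_b(P_w)$ is finite, with cells in $[-bw,nw]$.
\end{lemma}

\begin{proof}
The identity functor and $P_w$ agree to order $w$, and so do their composites with $\Sigma^\infty\Omega^b$. Hence $B_b(P_w)\simeq B_b({\rm id})$ by [Go, \S1]. By [Ar, AK], the latter spectrum has layers
$$
\Sigma^b\,\Conf_j({\bf R}^b)_+\wedge_{\Sigma_j}(S^{n-b})^{\wedge j},\qquad1\leq j\leq w.
$$
The space $\Conf_j({\bf R}^b)$ is equivalent to a finite free $\Sigma_j$-complex of dimension $(b-1)(j-1)$. So the $j$-th layer is finite with cells in $[-bj,nj]$.
\end{proof}

\section{On the Homotopy Groups of the $n$-sphere}

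In this section, we produce periodic classes on $S^n$ and prove the lower bound in Theorem~\ref{main}. Until Theorem~\ref{lower}, assume that $n$ is odd or that $p=2$.

Let $\bar\rho$ be the reduced real regular representation of $(\Z/p)^r$, and let $\epsilon_r\in\Z_{(p)}[GL_r(\F_p)]$ be the Steinberg idempotent. Let $L(r,n)$ be the summand which $\epsilon_r$ splits off the Thom spectrum of $n\bar\rho$ over $B(\Z/p)^r$. The following facts are due to Arone--Mahowald, Arone--Dwyer and Mitchell--Priddy [AM, AD, MP]; see also [Be] for $p=2$.

\begin{theorem}\label{AM}
Let $n\geq1$.
\begin{enumerate}
\item $D_j(S^n)$ is contractible unless $j$ is a power of $p$, and $D_{p^r}(S^n)\simeq\Sigma^{n-r}L(r,n)$. The suspension maps between layers are induced by the inclusions of multiples of $\bar\rho$.
\item The map $\Sigma^\infty_+B(\Z/p)^r\to L(r,1)$ given by the zero section has a right inverse.
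\item $H^*L(r,n)$ is free over $A(r-2)$ for $r\geq2$.
\item $\Phi S^n\to\Phi P_{p^r}(S^n)$ is an equivalence for $r\geq h+1$.
\end{enumerate}
\end{theorem}

We first check that there is something to detect. For $h=2$ and $n$ odd, much finer calculations are given in [Wa, Zh].

\begin{proposition}\label{nonzero}
If $n\geq2$, then $K_*\Phi S^n\neq0$ for every $h\geq1$.
\end{proposition}

\begin{proof}
Let $E$ be Morava $E$-theory of height $h$, with formal group ${\bf G}$ and coordinate $x$. For a finitely generated $E^0$-module killed by a power of $p$, let $\ell$ denote its length at the prime ideal $(p)$. Put $\chi(Y)=\ell(E^0Y)-\ell(E^1Y)$ whenever both terms are defined. This is additive in cofiber sequences. We show that
\begin{equation}\label{chi}
\chi(\Phi S^{2u+1})=\pm u\prod_{i=1}^{h-1}(p^i-1).
\end{equation}

By Theorem~\ref{AM}(2), $E^*L(r,1)$ is even, and $M_r=E^0L(r,1)$ is a finitely generated free summand of $E^0B(\Z/p)^r$. Let $\gamma$ be the Euler class of $\bar\rho\otimes{\bf C}$. Under the Thom isomorphism, the map $L(r,1)\to L(r,2u+1)$ induces multiplication by $\gamma^u$ on $M_r$. We compute the determinant of $\gamma$.

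Extend scalars to an algebraic closure of the fraction field of $E^0$. Then $E^0B(\Z/p)^r$ becomes the ring of functions on $\Hom(\F_p^r,{\bf G}[p])$, where ${\bf G}[p]\cong\F_p^h$. The function $\gamma$ vanishes at the homomorphisms that are not injective. At an injection with image $U$, its value is $\prod_{a\in U-0}x(a)$.

The elements of $M_r$ restrict to zero on proper subgroups of $(\Z/p)^r$, since these have fixed vectors in $\bar\rho$. On the other hand, $M_r$ contains $\gamma\,\epsilon_rE^0B(\Z/p)^r$. So $M_r$ becomes the image of $\epsilon_r$ on the functions supported on injections. Each $r$-dimensional subspace $U$ gives one free $GL_r$-orbit, and so contributes $p^{r(r-1)/2}$ dimensions.

Each nonzero $a\in{\bf G}[p]$ lies in $\binom{h-1}{r-1}_p$ such subspaces, and $\prod_{a\neq0}x(a)$ is a unit multiple of $p$. Hence, for $r\geq1$, the determinant of $\gamma$ is a unit multiple of $p^{l_r}$, where
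$$
l_r=p^{r(r-1)/2}\binom{h-1}{r-1}_p .
$$
Thus $\gamma^u$ is injective on $M_r$, and its cokernel has length $ul_r$.

Compare the Goodwillie towers along $S^1\to\Omega^{2u}S^{2u+1}$. The map is an equivalence on the layer $r=0$, and $\Phi S^1\simeq*$. Theorem~\ref{AM} and the Gauss binomial theorem now give
$$
\pm\chi(\Phi S^{2u+1})=u\sum_{r=1}^h(-1)^{r-1}l_r=u\prod_{i=1}^{h-1}(1-p^i).
$$
This is (\ref{chi}).

If $p=2$ and $n=2u$, apply $\Phi$ to the fibration $S^{2u-1}\to\Omega S^{2u}\to\Omega S^{4u-1}$. Since $u-1\neq2u-1$, formula (\ref{chi}) gives $\chi(\Phi S^{2u})\neq0$. So $E^*\Phi S^n\neq0$ in all cases. As $E$ is $K(h)$-local, the proposition follows.
\end{proof}

From now on $n\geq2$. We write $L_r=D_{p^r}(S^n)$, a connective spectrum of finite type.

\begin{lemma}\label{layers}
The $v_h$-torsion in $k(h)_*L_r$ is killed by $v_h$. The skeleton of $L_r$ of dimension $np^r+2rp^h$ maps onto $K_*L_r$.
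\end{lemma}

\begin{proof}
By the Thom isomorphism for multiples of $\bar\rho\otimes{\bf C}$ and Theorem~\ref{AM}, the module $k(h)_*L_r$ is a summand of $k(h)_*(B(\Z/p)^r_+)$, shifted up by at most $np^r$. The module spectrum $k(h)\wedge B\Z/p_+$ is a wedge of the $\Sigma^{2i}k(h)$ with $0\leq i<p^h$ and of suspensions of $H$. By induction on $r$, $k(h)\wedge B(\Z/p)^r_+$ is a wedge of suspensions of $H$ and of copies of $\Sigma^ik(h)$ with $i\leq2rp^h$.
\end{proof}

We apply Section 4 with $X=S^n$ and $w=p^{h+4}$. Let $b$ be as in Definition~\ref{sharp} and let $d$ be as in Proposition~\ref{T}. Put
$$
t_0=100\,\big(b+d+nw+2(h+4)p^h\big)=p^{O(h)}.
$$

\begin{definition}
A finite spectrum $Z$ is {\bf narrow at $t$}, with width at most $\omega$, if $t\geq t_0$ and $Z$ has cells in $[t-\omega,t]$, where $\omega\leq t/5$.
\end{definition}

By the Freudenthal theorem, such a $Z$ is the suspension spectr of a space $\Sigma^bZ_0$, which we choose and also denote by $Z$. Moreover, every stable map to $Z$ from a narrow spectrum of dimension at most $3t/2$ is the $b$-fold suspension of a map of spaces.

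\begin{lemma}\label{raise}
Let $Z$ be narrow at $t$, with width at most $\omega$.
\begin{enumerate}
\item Let $6t/5\leq t'\leq3t/2$ and put $s=\lfloor(t'-t-d)/\nu\rfloor$. Then $T_s\wedge Z$ is narrow at $t'$, with width at most $\omega+3d$.
\item Let $t'\geq2t$ and put $l=\lceil\log_{3/2}(t'/t)\rceil$. There are a finite spectrum $T$ with cells in $[t'-t-3dl,\,t'-t]$ and a $K_*$-surjection $T\to\Sp$ such that $T\wedge Z$ is narrow at $t'$, with width at most $\omega+3dl$.
\end{enumerate}
In both cases, the map to $Z$ is surjective on $K_*$ and is the $b$-fold suspension of a map of spaces.
\end{lemma}

\begin{proof}
In (1), the cells of $T_s$ lie in $[t'-t-3d,t'-t]$, and $t/5+3d\leq t'/5$. For (2), go from $t$ to $t'$ in $l$ steps of equal ratio. This ratio lies between $\sqrt{3/2}>6/5$ and $3/2$, so (1) applies at each step. Let $T$ be the smash product of the spectra $T_s$ used. Each step desuspends by the remark above, and is surjective on $K_*$ by the K\"unneth theorem.
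\end{proof}

For $j\leq w$, a {\em model for $P_j$ at $t$} is a map of spaces $f:Z\to P_j(S^n)$ such that $Z$ is narrow at $t$ and $f_\sharp$ is surjective.

\begin{lemma}\label{low}
There is a model for $P_w$ at some $t_1=p^{O(h)}$.
\end{lemma}

\begin{proof}
The point is a model for $P_0$ at $t_0$, and models lift through contractible layers. There are $h+5$ other layers. So it suffices to show, for $j=p^r\leq w$, that a model $f:Z\to P_{j-1}(S^n)$ at $t$ yields a model for $P_j$ at $101t$.

The obstruction to lifting $f$ is a stable map $o:Z\to\Sigma L_r$. Factor it through the skeleton of dimension $\lfloor t\rfloor+\nu+1$, and let $Z'\to Z$ be the fiber of the map to this skeleton. The cells of $Z'$ lie in $[0,2t]$.

We claim that the image of $K_*Z'\to K_*Z$ contains the kernel of $o_*$. The $\F_p[v_h]$-module $k(h)_*Z$ is generated in degrees at most $t$. Its image in $K_*\Sigma L_r$ is finitely generated and torsion-free, hence free. So the kernel of $k(h)_*Z\to K_*\Sigma L_r$ is a direct summand, and it too is generated in degrees at most $t$. Let $z$ be one of its generators. By Lemma~\ref{layers}, $o_*(v_hz)=0$ in $k(h)_*\Sigma L_r$. This class has degree at most $t+\nu$, so it vanishes already in the skeleton. Hence $v_hz$ lifts to $Z'$, which proves the claim.

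Let $Z''$ be the $t$-skeleton of $L_r$. It maps onto $K_*L_r$ by Lemma~\ref{layers}. Choose $T$ by Lemma~\ref{raise}(2) with $t'=100t$. Here $l=12$, so the cells of $T$ lie in $[98t,99t]$. Then $T\wedge Z'$ and $T\wedge Z''$ are narrow at $101t$, and both of the maps
$$
T\wedge Z'\to T\wedge Z\to Z
$$
are $b$-fold suspensions. Their composite with $o$ is null, since it factors stably through $Z'$. We therefore obtain a lift $T\wedge Z'\to P_j(S^n)$. We also have the composite $T\wedge Z''\to\Omega^\infty L_r\to P_j(S^n)$. Let $g$ be the wedge sum of these two maps.

To see that $g_\sharp$ is surjective, let $x\in K_*\Phi P_j(S^n)$. Its image in $K_*\Phi P_{j-1}(S^n)$ is $f_\sharp z$ for some $z$, and $o_*z=0$ by naturality. By the claim, $z$ lifts to a class $z'\in K_*(T\wedge Z')$. Then $x-g_\sharp z'$ comes from $K_*L_r$, and hence from $K_*(T\wedge Z'')$.
\end{proof}

\begin{lemma}\label{high}
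There is a model for $P_w$ at some $t_2=p^{O(h)}$ which factors through $S^n$.
\end{lemma}

\begin{proof}
Suppose that a model $Z$ for $P_w$ at $t$ has been lifted to $P_{p^r-1}(S^n)$, where $r\geq h+5$. Apply Lemma~\ref{raise}(1) with $t'=3t/2$. Then $s-1\geq t/(3\nu)$, and $T_s\wedge Z$ is again a model for $P_w$. The obstruction to lifting it to $P_{p^r}(S^n)$ is a stable map
$$
T_s\wedge Z\to Z\to\Sigma L_r
$$
of Adams filtration at least $s-1$.

By Theorem~\ref{AM}(3) and Lemma~\ref{vanish}, the Adams $E_2$-term of $\Sigma L_r$ vanishes in filtrations $\geq s-1$ in all stems less than $(s-1)(2p^{r-2}-1)$. We have
$$
(s-1)(2p^{r-2}-1)\geq\frac{t}{3\nu}\cdot8\nu>\frac{3t}2\geq\dim(T_s\wedge Z).
$$
By induction on the cells of the source, the Adams $E_2$-term for $[T_s\wedge Z,\Sigma L_r]$ vanishes in these filtrations. So the obstruction is null.

Starting from Lemma~\ref{low}, we obtain for each $r\geq h+5$ a model for $P_w$ which lifts to $P_{p^r}(S^n)$ and is narrow at some $t\leq(3/2)^rt_1$. The map $S^n\to P_{p^r}(S^n)$ is at least $p^r$-connected, since the identity functor is $1$-analytic [Go]. As $p\geq2$, we have $p^r>(3/2)^rt_1$ for some $r=O(h)$. For this $r$ the model lifts to $S^n$.
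\end{proof}

We collect what has been proved.

\begin{theorem}\label{effective}
There are integers $b\leq B=p^{O(h)}$, a finite spectrum $F$ with cells in $[-B,B]$, and a map $\Sigma^b\Sigma^\infty\Omega^bS^n\to F$ with the following property. For every $t\geq B$ there is a map from a finite complex $Z_0\to\Omega^bS^n$ such that $Z=\Sigma^b\Sigma^\infty Z_0$ has cells in $[t-B\log t,\,t]$ and the composite
$$
Z\to\Sigma^b\Sigma^\infty\Omega^bS^n\to F
$$
is nonzero on $K_*$.
\end{theorem}

\begin{proof}
Take $F=B_b(P_w)$ and $B=\lceil2t_2\rceil+bw$. Lemma~\ref{finite} gives the statement on the cells of $F$. Apply Lemma~\ref{raise}(2) to the model of Lemma~\ref{high}. This gives a model $f$ at $t$ which factors through $S^n$ and has width at most
$$
t_2/5+3d\lceil\log_{3/2}t\rceil\leq B\log t .
$$
The map $f_\sharp$ is onto $K_*\Phi P_w(S^n)$, which is nonzero by Theorem~\ref{AM}(4) and Proposition~\ref{nonzero}. By definition, $f_\sharp$ factors through the effect on $K_*$ of the displayed composite.
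\end{proof}

\begin{theorem}[Theorem \ref{main}]\label{lower}
Let $p$ be a prime and let $n\geq2$. There is $c>0$ such that
$$
\max_{N\leq j\leq2N}\rank_p\pi_j(S^n)\geq\exp(c\log^3N)
$$
for all sufficiently large $N$.
\end{theorem}

\begin{proof}
If $p$ is odd and $n$ is even, then $\pi_j(S^{2n-1})$ is $p$-locally a summand of $\pi_j(S^n)$. So we may assume that $n$ is odd or $p=2$.

Choose an integer $C_1\geq1$ such that $B\leq p^{C_1h}$ in Theorem~\ref{effective} for all $h$. Use Notations~\ref{param} with
$$
m=(C_1+1)h+\lfloor h/2\rfloor .
$$
For large $h$ we then have $2B\log(2q\Delta)\leq q$.

When $h$ increases by one, $q$ is multiplied by at most $p^{C_1+2}$, while $\Delta/\delta$ tends to infinity with $h$. So the intervals $[4q\delta,q\Delta]$ for consecutive large values of $h$ overlap. Given a large $N$, we may therefore choose $h$ with
$$
4q\delta\leq N\leq q\Delta .
$$
Then $\log N=\Theta(h)$.

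Apply Theorem~\ref{effective} with $t=N+q$. The cells of $Z$ lie in $[N,N+q]$, and those of $F$ lie in $[-q/2,q/2]$. The map from $Z_0$ lifts to the $(N-b-1)$-connected cover $Y$ of $\Omega^bS^n$. Put $E=\Sigma^b\Sigma^\infty Y$. We obtain maps
$$
Z\to E\to F
$$
whose composite is nonzero on $K_*$. By the Freudenthal theorem, $\pi_jE=0$ for $j<N$, and
$$
\pi_jE\cong\pi_j(S^n)\qquad\text{for }N\leq j\leq2N-b-2 .
$$

The number $t'=N+q+2q\delta$ satisfies $t'+q<2N\leq2q\Delta$. In particular $t'\leq2N-b-2$. So Theorem~\ref{counting} applies, and gives
$$
\max_{N\leq j\leq2N}\rank_p\pi_j(S^n)\ \geq\ \frac{p^{\lfloor h/16\rfloor^3}}{(2N+1)^{2m+2}} .
$$
The logarithm of the numerator is $\Theta(h^3)$, and that of the denominator is $O(h^2)$. This proves the theorem.
\end{proof}

For a simply connected space $X$ of finite type, Burklund and Senger prove [Bu, Theorem A.2] that
$$
\rank_p\pi_jX\leq\exp(O(\log^3j))\sum_{i<j}\dim H_i(\Omega X).
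$$
For $X=S^n$ the sum is at most $j$. This supplies the upper bound in Theorem~\ref{main}.

\section{Applications}

In this section, we return to the groups and spaces of [Wu].

\begin{proof}[Proof of Corollary~\ref{centers}]
We have $Z(G_j)\cong\pi_{j+2}(S^3)$ for $j\geq1$. Apply Theorem~\ref{main} with $n=3$.
\end{proof}

Thus $G_j$ has $j+1$ generators, while the number of generators of its center is not bounded by any polynomial in $j$. By [Wu, Theorem 1.4], the same growth law holds for the quotients of intersections by symmetric commutator subgroups described there.

\begin{corollary}
Every finite elementary abelian $p$-group embeds in $\pi_j(S^n)$ for infinitely many $j$, for each $n\geq2$. If $p$ is odd, a finite abelian $p$-group embeds in some homotopy group of $S^2$ if and only if it is elementary abelian.
\end{corollary}

\begin{proof}
The groups $\pi_j(S^n)$ are finite for $j\geq2n$, so the first statement follows from Theorem~\ref{main}. For $p$ odd, Selick [Sl] proved that $p$ annihilates the $p$-primary torsion of $\pi_*(S^3)$, and hence that of $\pi_*(S^2)$.
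\end{proof}

\begin{proof}[Proof of Corollary~\ref{kpi}]
Let $X=\Sigma K(\pi,1)$. If $\widetilde H_*(X;\F_p)$ is one-dimensional, then $X$ is $p$-locally a sphere of dimension at least $2$, and Theorem~\ref{main} applies.

Otherwise $H_*(\Omega X;\F_p)$ is a tensor algebra on at least two generators. Its Poincar\'e series then has radius of convergence less than $1$. By Iriye's theorem [Ir], so does $\sum_j\rank_p\pi_j(X)\,z^j$. In this case the ranks are exponentially large for infinitely many $j$.
\end{proof}

\end{document}
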